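\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{quantization}{Quantization theorem}
\newtheorem*{duflo}{Duflo type theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\Mtil}{\widetilde{M}}

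\begin{document}

\title[Quantization theorem for integrable systems]{Quantization Theorem for Algebraically Completely Integrable Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An integrable system is algebraically completely integrable when its general level set is an open subset of an abelian variety on which the flows are linear. We prove that every such system of finite volume can be quantized, whatever its singularities: the phase space has a deformation quantization in which the Hamiltonians lift to commuting elements. On a symplectic phase space, the volume condition only restricts the growth of the periods at a general point of the discriminant. Consequently, a homogeneous system of this kind on a cotangent bundle consists of the symbols of commuting differential operators, as Beilinson and Drinfeld proved for the Hitchin system. We also obtain a Duflo type theorem: a quantization of a projective Lagrangian fibration over a smooth affine base leaves the algebra of global functions undeformed if and only if its characteristic class vanishes on a smooth fibre.
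\end{abstract}

\maketitle

\section{Introduction}

Functions $f_1,\dots,f_n$ in involution on a Poisson manifold $M$ make it a $\mathfrak g$-manifold, with $\mathfrak g$ abelian. Kontsevich's formality theorem \cite{Ko1} deforms the functions on $M$ into a noncommutative algebra over $\CC[[\hbar]]$. Its version for $\mathfrak g$-manifolds, due to Dolgushev \cite{Do} and to Liao, Sti\'enon and Xu \cite{LSX}, takes the action into account. Neither theorem says whether the $f_i$ can be corrected by powers of $\hbar$ so that they still commute after the deformation. This is the quantization problem for integrable systems; see \cite{GvS}, \cite{ST} and \cite[Problem~7.1]{BMMT}.

The obstructions lie in the second Chevalley--Eilenberg cohomology of $\mathfrak g$ with coefficients in functions. For polynomial systems on $\CC^{2n}$, Garay and van Straten \cite{GvS} showed that they vanish if this cohomology happens to be torsion free over $\CC[f_1,\dots,f_n]$. The quantizations known for particular systems typically use extra structure, such as an $R$-matrix, Dunkl operators, or an affine Lie algebra at the critical level.

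This Note solves the problem for systems that are linearized on abelian varieties, under a volume condition and with no extra structure. All varieties are complex, irreducible and quasi-projective. A \emph{quantization} of a Poisson variety $M$ is a Zariski sheaf $\cO_\hbar$ of flat, complete $\CC[[\hbar]]$-algebras with $\cO_\hbar/\hbar=\cO_M$, whose commutator induces the Poisson bracket. Let $M$ be a smooth Poisson variety and $B$ a smooth affine variety. A morphism $f:M\to B$ is an \emph{algebraically completely integrable system} (compare \cite{AvMV}) if
\begin{itemize}
\item[(a)] the functions $f^*h$, $h\in\cO(B)$, Poisson commute;
\item[(b)] the general fibre is a dense open subset of an abelian variety, and the Hamiltonian vector fields of the $f^*h$ restrict to exactly its translation invariant vector fields;
\item[(c)] $f(M)$ meets every divisor of $B$ in a dense subset.
\end{itemize}
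When $f$ is flat, (c) can always be arranged by deleting a divisor from $B$.

The system has \emph{finite volume} if $M$ has a nowhere vanishing algebraic volume form $\nu$ such that $\int_{f^{-1}(K)}|\nu|^2<\infty$ for every compact $K\subset B$. For a polynomial map $\CC^N\to\CC^m$, this says that the sets $\{|f|\le C\}$ have finite Lebesgue measure.

If $(M,\omega)$ is symplectic of dimension $2n$, we take $\nu=\omega^n$. Up to a constant, the density of $f_*|\nu|^2$ at a general point $b$ is then the covolume $v(b)$ of the lattice of periods of the flows. We call a symplectic system \emph{tame} if $v$ is integrable near at least one point of each irreducible divisor of $B$. This holds, for instance, if the periods grow at most logarithmically at a general point of each component of the discriminant. It also holds if $f$ extends to a proper morphism on a smooth symplectic variety.

We prove two theorems. In the second, $c(\cO_\hbar)\in\hbar H^2(M,\CC)[[\hbar]]$ is Fedosov's characteristic class with its classical term removed (see Section~\ref{sec:fedosov}).

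\begin{quantization}
Let $f:M\to B$ be an algebraically completely integrable system which has finite volume, or which is symplectic and tame. Then there exist a quantization $\cO_\hbar$ of $M$ and a morphism of $\CC[[\hbar]]$-algebras
\[ \cO(B)[[\hbar]]\longrightarrow\Gamma(M,\cO_\hbar) \]
which reduces to $f^*$ modulo $\hbar$.
\end{quantization}

\begin{duflo}
Let $f:M\to B$ be a projective morphism with connected fibres from a smooth symplectic variety onto a smooth affine variety, whose general fibre $F$ is Lagrangian. For a quantization $\cO_\hbar$ of $M$, the following are equivalent:
\begin{enumerate}
\item $c(\cO_\hbar)$ restricts to zero on $F$;
\item $f^*$ lifts to an isomorphism of algebras $\cO(B)[[\hbar]]\cong\Gamma(M,\cO_\hbar)$;
\item $H^\bullet(M,\cO_\hbar)$ is a flat, graded commutative deformation of $H^\bullet(M,\cO_M)$.
\end{enumerate}
Every class in $\hbar H^2(M,\CC)[[\hbar]]$ vanishing on $F$ is the class of a quantization.
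\end{duflo}

In both theorems the special fibres may be singular, reducible and nonreduced. In the homogeneous case the result is not merely formal. A tame system on $T^*X$ whose Hamiltonians are homogeneous in the momenta consists of the symbols of commuting differential operators on half-densities of $X$ (Corollary~\ref{cor:operators}).

Duflo's theorem says that the passage from $S(\mathfrak g)$ to $U(\mathfrak g)$ does not deform the algebra of invariants. Beilinson and Drinfeld \cite{BD} found an analogue for the moduli stack of $G$-bundles on a curve: the global differential operators on half-densities form a commutative algebra whose symbols are the Hitchin Hamiltonians. Frenkel and Teleman \cite{FT} studied the higher cohomology. These results rest on the centre of an affine vertex algebra. Our theorems show that the phenomenon is a general property of Lagrangian fibrations.

The proof has three steps. Over the smooth fibres, every partial quantization extends (Section~\ref{sec:generic}). The minimal model program completes the system to a projective one with trivial canonical sheaf (Section~\ref{sec:mmp}). On this completion the obstructions lie in modules which are torsion free by a theorem of Koll\'ar, so they vanish everywhere (Section~\ref{sec:main}).

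\section{Preliminary: Fedosov resolutions}\label{sec:fedosov}

We need Fedosov's construction \cite{Fe} in the algebraic setting; compare \cite{NT,BK}. Partitions of unity are replaced by Jouanolou's device \cite{Jo}: a smooth variety $M$ is the base of a torsor $p:Y\to M$ under a vector bundle, with $Y$ affine. Let $M\to V$ be a smooth morphism. By the Poincar\'e lemma along the fibres of $p$, the complexes of global forms
\begin{equation}\label{eq:three}
\Omega^\bullet(Y)\longrightarrow\Omega^\bullet(Y/V)\longrightarrow\Omega^\bullet(Y/M)
\end{equation}
compute the natural maps $H^\bullet(M,\CC)\to H^\bullet_{\dR}(M/V)\to H^\bullet(M,\cO_M)$.

For a smooth variety $Z$, let $J_Z$ be the bundle of infinite jets of functions, with its canonical flat connection. Tensor products with such bundles are completed.

\begin{lemma}\label{lem:jets}
Let $g:Y\to Z$ be a smooth morphism of smooth varieties with $Y$ affine. Taking the constant term of a jet defines a quasi-isomorphism $\Omega^\bullet(Y,g^*J_Z)\to\Omega^\bullet(Y/Z)$.
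\end{lemma}

\begin{proof}
Give weight one to $g^*\Omega^1_Z$ and to the ideal of jets with zero constant term. This defines a complete decreasing filtration by subcomplexes. Its graded piece of weight $w$ is the relative de Rham complex with coefficients in the Koszul complex $\bigoplus_{i+j=w}\Omega^i_Z\otimes S^j\Omega^1_Z$. The latter is acyclic for $w>0$.
\end{proof}

Now let $(M,\omega)$ be symplectic. The bundle $\cW=\prod_k S^k\Omega^1_M$ of formal functions on the tangent spaces has a fibrewise Poisson bracket $\{\,,\}$. We write $\star$ for the fibrewise Moyal product on $\cW[[\hbar]]$, and $[\,,]$ for its commutator divided by $\hbar$. This bracket is even in $\hbar$, and it equals $\{\,,\}$ when one argument has degree at most two. Put $\fL^\bullet=\Omega^\bullet(Y,p^*\cW)$.

A \emph{formal Darboux chart} is a Poisson isomorphism from a fibre of $J_M$ to the corresponding fibre of $\cW$ which is tangent to the identity. These charts form a torsor under the group $\exp(S^{\ge3}\Omega^1_M)$, which is filtered with vector bundles as quotients. Since $Y$ is affine, we can choose a family of charts over $Y$, and a symplectic connection $\nabla$ on $p^*T_M$. Its curvature $R_\nabla\in\fL^2$ is fibrewise quadratic. The flat connection of $p^*J_M$ becomes
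\[ D_0=\nabla+\{\gamma_0,\cdot\}, \]
where $\gamma_0\in\fL^1$ has no constant term and has linear term given by $dp$. By Lemma~\ref{lem:jets}, $H^\bullet(\fL,D_0)=H^\bullet(M,\cO_M)$. We denote by $\tau(h)$ the flat section corresponding to a function $h$.

Since $D_0$ is flat, $\Theta_0=R_\nabla+\nabla\gamma_0+\frac12\{\gamma_0,\gamma_0\}$ is a scalar $2$-form. It therefore depends only on the linear term of $\gamma_0$, and it equals $p^*\omega$ up to sign. Given a series $\Theta\equiv\Theta_0\pmod\hbar$ of closed $2$-forms on $Y$, Fedosov's equation is
\begin{equation}\label{eq:fedosov}
C(\gamma):=R_\nabla+\nabla\gamma+\tfrac12[\gamma,\gamma]=\Theta,\qquad\gamma\in\gamma_0+\hbar\fL^1[[\hbar]].
\end{equation}
For a solution $\gamma$, the derivation $D_\gamma=\nabla+[\gamma,\cdot]$ has square zero. Over an affine open subset of $M$ it has no higher cohomology, because this is so modulo $\hbar$. Hence its flat sections form a quantization $\cO_\gamma$ of $M$, and $(\fL[\hbar]/\hbar^k,D_\gamma)$ computes $H^\bullet(M,\cO_\gamma/\hbar^k)$. We set
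\[ c(\cO_\gamma)=[\Theta-\Theta_0]\in\hbar H^2(M,\CC)[[\hbar]]. \]
Every quantization is of this form. Indeed, its jets form a flat bundle of formal Weyl algebras \cite[\S3]{BK}, and over $Y$ the chosen charts lift to an isomorphism of this bundle with $p^*\cW[[\hbar]]$.

An element $a\in\fL^0[[\hbar]]$ whose reduction modulo $\hbar$ vanishes to order three defines the gauge transformation
\[ \gamma\longmapsto\gamma^a=e^{\ad a}\gamma-\frac{e^{\ad a}-1}{\ad a}\,\nabla a,\qquad C(\gamma^a)=e^{\ad a}C(\gamma). \]
It preserves $\cO_\gamma$ up to isomorphism. A change of charts is realized by such a transformation with $a$ independent of $\hbar$. A change of $\nabla$ is absorbed by adding a quadratic term to $\gamma$. So we may change both choices freely.

\begin{lemma}\label{lem:obstruction}
Suppose that $\gamma$ solves \eqref{eq:fedosov} modulo $\hbar^k$, with $k\ge1$.
\begin{enumerate}
\item The coefficient of $\hbar^k$ in $C(\gamma)-\Theta$ is $D_0$-closed. Its class in $H^2(M,\cO_M)$ vanishes if and only if $\gamma$ is congruent modulo $\hbar^k$ to a solution modulo $\hbar^{k+1}$.
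\item Let $\gamma'$ be another solution modulo $\hbar^k$, with $\gamma-\gamma'\equiv\hbar^l\epsilon\pmod{\hbar^{l+1}}$ and $1\le l<k$. Then $D_0\epsilon=0$, and transforming $\gamma$ by $\hbar^la$ replaces $\epsilon$ with $\epsilon-D_0a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the Bianchi identity $D_\gamma C(\gamma)=0$, the equation $d\Theta=0$, and the congruence $C(\gamma+\hbar^l\epsilon)\equiv C(\gamma)+\hbar^lD_0\epsilon\pmod{\hbar^{l+1}}$.
\end{proof}

\begin{remark}\label{rem:weights}
Suppose that $\CC^*$ acts on $M$ and that $\omega$ has weight $w$. Jouanolou's construction is equivariant when it is applied to an equivariant projective embedding. The connection and the charts can be chosen invariant, since $\CC^*$ is reductive. Give $\hbar$ the weight $w$ and take $\Theta=\Theta_0$. Projection onto a weight component commutes with $D_0$. Thus Lemma~\ref{lem:obstruction} remains valid for solutions that are even in $\hbar$ and homogeneous of weight $w$, with gauge parameters of the same kind. In part (2), $\epsilon$ then has weight $(1-l)w$.
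\end{remark}

\section{Quantization away from the singular fibres}\label{sec:generic}

\subsection{Symplectic varieties}\label{sec:adapted}

Let $M$ be symplectic and let $f:M\to V$ be a smooth morphism with Lagrangian fibres. Put $\cP=\prod_kS^kf^*\Omega^1_V\subset\cW$, and let $\cN$ be its Poisson normalizer. In suitable linear Darboux coordinates $(x,y)$ on a tangent space,
\[ \cP=\CC[[x]],\qquad\cN=\cP+\textstyle\sum_iy_i\cP. \]
The coefficient of $\hbar^k$ in the Moyal product involves $k$ derivatives in $y$ in total, and it is symmetric for even $k$. Hence $\star$ is the commutative product on $\cP$, and $[\,,]=\{\,,\}$ on $\cN$.

By the formal Carath\'eodory--Jacobi--Lie theorem, there exist formal Darboux charts carrying $f^*J_V$ onto $\cP$. They form a torsor under $\exp(\cN\cap S^{\ge3}\Omega^1_M)$, so we can choose a family of them over $Y$. Choose also $\nabla$ preserving $\ker df$. Then both $D_0$ and $\nabla$ preserve $p^*\cP$, and so $\gamma_0$ takes its values in $\cN$. Put $\fP^\bullet=\Omega^\bullet(Y,p^*\cP)$. We obtain
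\begin{equation}\label{eq:linear}
C(\gamma_0+\beta)=\Theta_0+D_0\beta\qquad\text{for all }\beta\in\hbar\fP^1[[\hbar]].
\end{equation}
By Lemma~\ref{lem:jets}, the inclusions $\Omega^\bullet(Y)\subset\fP^\bullet\subset\fL^\bullet$ are quasi-isomorphic to the maps \eqref{eq:three}.

\begin{proposition}\label{pro:generic}
Assume moreover that $V$ is affine and that $f$ is projective with connected fibres. Put $c=[\Theta-\Theta_0]$.
\begin{enumerate}
\item If $c$ vanishes on a fibre, every solution of \eqref{eq:fedosov} modulo $\hbar^k$ is gauge equivalent modulo $\hbar^k$ to an exact solution $\gamma_0+\beta$ with $\beta\in\hbar\fP^1[[\hbar]]$.
\item If $c$ vanishes on a fibre and $\gamma$ is a solution, the algebras $H^\bullet(M,\cO_\gamma/\hbar^k)$ are graded commutative, and the reduction maps between them are onto.
\item Conversely, if $\gamma$ is a solution and a system of \'etale coordinates $b_1,\dots,b_n$ on $V$ lifts to commuting sections of $\cO_\gamma$, then $c$ vanishes on the fibres.
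\end{enumerate}
\end{proposition}

\begin{proof}
We use two facts. First, the image of $c$ in $H^2(\fP)[[\hbar]]=H^2_{\dR}(M/V)[[\hbar]]$ is horizontal for the Gauss--Manin connection, so it is zero if and only if $c$ vanishes on one fibre. Second, $H^\bullet(\fP)\to H^\bullet(\fL)$ is onto, because the relative Hodge to de Rham spectral sequence degenerates and $V$ is affine.

(1) Choose $\beta$ with $D_0\beta=\Theta-\Theta_0$. By \eqref{eq:linear}, $\gamma_0+\beta$ is an exact solution. Suppose that $\gamma\equiv\gamma_0+\beta+\hbar^l\epsilon\pmod{\hbar^{l+1}}$ with $l<k$. Then $\epsilon$ is closed, so $\epsilon=\beta_l+D_0a$ with $\beta_l\in\fP^1$ closed. Replace $\beta$ by $\beta+\hbar^l\beta_l$ and transform $\gamma$ by $\hbar^la$. This raises $l$ by one, and we conclude by induction.

(2) Working modulo $\hbar^k$, we may assume that $\gamma=\gamma_0+\beta$. Then $(\fP[\hbar]/\hbar^k,D_0)$ is a graded commutative dg subalgebra of $(\fL[\hbar]/\hbar^k,D_\gamma)$. The induced map
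\[ H^\bullet(\fP)[\hbar]/\hbar^j\longrightarrow H^\bullet(M,\cO_\gamma/\hbar^j) \]
is onto for $j=1$, hence for all $j\le k$ by induction. Both assertions follow.

(3) Let $F_i\in\fL^0[[\hbar]]$ be the lifts, and suppose that $F_i\equiv\tau(b_i)+\hbar^lr_i\pmod{\hbar^{l+1}}$. Commutativity gives $\{\tau(b_i),r_j\}=\{\tau(b_j),r_i\}$. By the fibrewise formal Poincar\'e lemma, which is $\cO_Y$-linear, $r_i=\{\tau(b_i),a\}$ for some $a\in\fL^0$. Transforming by $\hbar^la$ removes the $r_i$. So we may assume that $F_i=\tau(b_i)$.

These sections are now flat for both $D_\gamma$ and $D_{\gamma_0}$, so they commute with $\beta=\gamma-\gamma_0$. Their centralizer in $\cW[[\hbar]]$ is $\cP[[\hbar]]$, as one sees order by order. Thus $\beta\in\hbar\fP^1[[\hbar]]$, and $\Theta-\Theta_0=D_0\beta$ by \eqref{eq:linear}.
\end{proof}

\subsection{Poisson varieties}\label{sec:poisson}

This subsection is used only when $M$ is not symplectic. Here the formality theorem replaces Fedosov's construction.

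Let $S$ be a power series ring over $\CC$ with maximal ideal $\fm$. An \emph{algebroid deformation} of $\cO_Z$ over $S$ is a stack which is locally given by a flat deformation of the algebra $\cO_Z$; see \cite{Ko2,Ye}. By an \emph{object} we mean a global object lifting the tautological one modulo $\fm$. The obstruction to lifting an object from $S/\fm^k$ to $S/\fm^{k+1}$ lies in $H^2(Z,\cO_Z)\otimes\fm^k/\fm^{k+1}$. If it vanishes, the lifts form a torsor under $H^1(Z,\cO_Z)\otimes\fm^k/\fm^{k+1}$. The endomorphisms of an object form a sheaf of algebras deforming $\cO_Z$.

The Hochschild complex of a local complete intersection is quasi-isomorphic, as a dgla, to its derived polyvector fields, naturally for \'etale morphisms. This is due to Pridham \cite{Pr}; for smooth varieties see \cite{Ko2,Ye}. Passing to Maurer--Cartan elements gives the statement that we use.

\begin{theorem}[\cite{Ko2,Ye,Pr}]\label{thm:formality}
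Let $Z$ be a local complete intersection variety. To each Poisson bracket $\varpi$ on $Z$ with coefficients in $\fm$ is attached an algebroid deformation $\cA(\varpi)$ over $S$, defined up to equivalence, whose commutator is $\varpi$ modulo $\fm^2$. This assignment commutes with \'etale pullback and with change of the ring $S$.
\end{theorem}

On a smooth variety these deformations are given by polydifferential operators, so they extend to the analytic topology.

\begin{proposition}\label{pro:poisson}
Let $f:A\to V$ be an abelian scheme over a smooth affine variety, with a Poisson bivector $\pi$ satisfying {\rm(a)} and {\rm(b)}. Let $\Delta\subset V$ be a small ball and $A_\Delta=f^{-1}(\Delta)$. On $A_\Delta$, every object of $\cA(\hbar\pi)$ modulo $\hbar^k$ extends to an object over $\CC[[\hbar]]$ whose sheaf of endomorphisms receives an algebra morphism from $f^{-1}\cO_\Delta[[\hbar]]$ lifting $f^*$.
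\end{proposition}

\begin{proof}
Choose functions on $V$ whose Hamiltonian vector fields locally form a vertical frame, and let $z_i$ be the times of their flows, measured from the zero section. Use the $z_i$ together with coordinates on $V$. The coefficients of $\pi$ do not depend on $z$, and by (a) it has no purely horizontal part. Thus $\pi=\pi_1+\pi_2$, where $\pi_j$ contains $j$ factors $\partial/\partial z_i$.

The isogeny $[2]$ is $z\mapsto2z$, so $[2]^*\pi_j=2^{-j}\pi_j$. Each $\pi_j$ is therefore a linear combination of $\pi$ and $[2]^*\pi$, and is a global algebraic bivector. The three Schouten brackets of $\pi_1$ and $\pi_2$ have different eigenvalues under $[2]^*$, so they vanish separately.

Take $S=\CC[[t_1,t_2]]$ and $\cA=\cA(t_1\pi_1+t_2\pi_2)$. By Theorem~\ref{thm:formality}, pullback by $[2]$ followed by the substitution $t_j\mapsto2^jt_j$ gives a functor $\Phi$ from the objects of $\cA$ to themselves. It acts on $H^q(A,\cO_A)\,t_1^it_2^j$ as multiplication by $2^{q+i+2j}$. Hence
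\begin{equation}\label{eq:weights}
\Phi-1\ \text{ is invertible on }\ H^q(A,\cO_A)\otimes\fm^k/\fm^{k+1}\qquad(q\ge0,\ k\ge1).
\end{equation}

Consider an object modulo $\fm^k$ together with an isomorphism to its image under $\Phi$. Its obstruction class is fixed by $\Phi$, hence is zero by \eqref{eq:weights}. The functor $\Phi$ acts affinely on the torsor of lifts, and has a fixed point by \eqref{eq:weights}. By induction we obtain an object over $S$ fixed by $\Phi$. Let $\cE$ be its sheaf of endomorphisms, so that $\Phi$ is a ring endomorphism of $\Gamma(A,\cE)$. By \eqref{eq:weights} with $q=0,1$, each $\Phi$-invariant section of $\cE/\fm^k$ has a unique $\Phi$-invariant lift to $\cE/\fm^{k+1}$. So the invariant subring maps isomorphically onto $\cO(V)$.

Now set $t_1=t_2=\hbar$. We get an object of $\cA(\hbar\pi)$ and an algebra morphism $\iota$ from $\cO(V)$ to its endomorphisms. In local trivializations, the coefficients of $\iota$ are differential operators, since inductively their Hochschild coboundaries are bidifferential. Therefore $\iota$ extends to $f^{-1}\cO_\Delta[[\hbar]]$ on $A_\Delta$.

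Let $(a_{ij})$ be a \v{C}ech cocycle on $A_\Delta$ with values in $\hbar f^{-1}\cO_\Delta[[\hbar]]$. Regluing our object by $\exp\iota(a_{ij})$ gives a new object, whose endomorphisms still receive $\iota$. By Hodge theory, $H^1(A_\Delta,f^{-1}\cO_\Delta)\to H^1(A_\Delta,\cO)$ is onto. So, choosing $(a_{ij})$ order by order, we obtain every object modulo $\hbar^k$ in this way.
\end{proof}

\section{Minimal model of an integrable system}\label{sec:mmp}

We refer to \cite{KM} for the minimal model program (MMP). Let $Z\to B$ be a projective surjection of normal varieties with connected fibres. A divisor $E$ on $Z$ is \emph{very exceptional} if it does not dominate $B$, and every prime divisor of $B$ is the image of a prime divisor not contained in $E$. We use three results, in which each MMP is run over $B$ with scaling of an ample divisor.
\begin{itemize}
\item[(M1)] \cite{Lai}, \cite[\S2]{HX}. If $Z$ is smooth and the general fibre has a good minimal model, the $K_Z$-MMP ends with a variety whose canonical divisor is semiample over $B$.
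\item[(M2)] \cite[Theorem~1.8]{Bi}. If $(Z,G)$ is a $\mathbb Q$-factorial klt pair and $K_Z+G\sim_{\mathbb Q}E$ with $E$ effective and very exceptional, the $(K_Z+G)$-MMP terminates and contracts $E$.
\item[(M3)] \cite[Theorem~1.4]{GKKP}. A regular differential form on the smooth locus of a klt variety extends regularly to every resolution.
\end{itemize}

\begin{proposition}\label{pro:model}
Let $f:M\to B$ satisfy {\rm(a)--(c)} and have finite volume, with $B$ smooth but not necessarily affine. Then $M$ is an open subset of a Poisson variety $\Mbar$, projective over $B$, such that:
\begin{enumerate}
\item $\Mbar$ has terminal singularities and $\nu$ trivializes its canonical sheaf;
\item the general fibre of $\Mbar\to B$ is an abelian variety;
\item outside a closed subset of codimension at least four, $\Mbar$ is a local complete intersection;
\item if $M$ is symplectic and $\nu=\omega^n$, the smooth locus of $\Mbar$ is symplectic and its complement has codimension at least four.
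\end{enumerate}
If $f$ is $\CC^*$-equivariant, $\Mbar$ can be chosen so that the action extends.
\end{proposition}

\begin{proof}
Embed $M$ as an open subset of a smooth variety $\Mtil$ projective over $B$. The form $\nu$ is locally square integrable on $\Mtil$, so it is regular. Its divisor $E$ is an effective canonical divisor disjoint from $M$. The general fibre is birational to an abelian variety, so (M1) applies. Let $\Mbar$ be the resulting terminal $\mathbb Q$-factorial variety. The curves contracted at each step are negative on the transform of $E$, hence lie in its support. So $M$ remains an open subset of $\Mbar$. In the equivariant case we choose $\Mtil$ equivariantly, and each step is equivariant because $\CC^*$ is connected.

Let $\overline E$ be the divisor of $\nu$ on $\Mbar$. On the general fibre it is effective, semiample and of Iitaka dimension zero, hence zero. By (c), $\overline E$ is then very exceptional. As $K_{\Mbar}$ is already nef over $B$, (M2) gives $\overline E=0$. This proves (1). The general fibre is a terminal minimal model of an abelian variety. Since an abelian variety contains no rational curve, it is its own unique minimal model. This proves (2).

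We now extend the Poisson bivector $\pi$. Let $P$ be its reduced polar divisor on $\Mbar$. Over a dense open subset of $B$, the Hamiltonian vector fields are regular on $\Mbar$ by (b). Their flows preserve $\pi$ and are transitive on the fibres, so $P$ does not dominate $B$. By (c), $P$ is very exceptional. Apply (M2) to $(\Mbar,\varepsilon P)$ for a small rational $\varepsilon>0$. We obtain a birational contraction $\Mbar\dashrightarrow M'$ onto a klt variety, which contracts $P$. The form $\iota_\pi\nu$ has no polar divisor on $M'$. By (M3) it is regular on every resolution of $M'$, and thus along each component of $P$. Since $\nu$ has no zeros on $\Mbar$, we get $P=0$. By normality, $\Mbar$ is a Poisson variety.

The variety $\Mbar$ is Gorenstein and terminal, and so is a general threefold section of it. Gorenstein terminal threefolds have hypersurface singularities \cite[\S5.3]{KM}. Hence $\Mbar$ has hypersurface singularities in codimension three, which proves (3).

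In case (4), $\pi^n$ is dual to $\nu$ up to a constant, so $\pi$ is nondegenerate on the smooth locus. By (M3), $\Mbar$ has symplectic singularities. Terminal symplectic singularities have codimension at least four \cite{Na,Ka}.
\end{proof}

For symplectic systems, the volume need only be tested in codimension one.

\begin{proposition}\label{pro:tame}
A tame system has finite volume with respect to $\nu=\omega^n$.
\end{proposition}

\begin{proof}
Let $\Sigma\subset B$ be the set of points near which $v$ is not integrable. It is the image of the polar divisor of $\omega^n$ on any smooth model projective over $B$. It is therefore Zariski closed, and it has codimension at least two by tameness.

Apply Proposition~\ref{pro:model} over $B\setminus\Sigma$, compactify the result over $B$, and resolve the singularities. We obtain a smooth variety $\Mtil$ and a projective morphism $f:\Mtil\to B$ whose general fibre is an abelian variety. By (M3), $\omega$ is regular over $B\setminus\Sigma$. Let $\kappa$ be a K\"ahler form in an ample class on $\Mtil$. Then
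\[ T=f_*\big(\omega\wedge\overline\omega\wedge\kappa^{n-1}\big) \]
is a closed positive $(1,1)$-current on $B\setminus\Sigma$. Since $\Sigma$ has codimension at least two, $T$ extends to a closed positive current on $B$ \cite{Ha}.

Suppose that $\omega^n$ has a pole along a prime divisor $Q\subset\Mtil$. Choose a smooth modification $B'\to B$ on which $Q$ dominates a divisor $D$. The pullback $T'$ of $T$, defined through local potentials, is closed and positive. Take algebraic local coordinates $s_1,\dots,s_n$ at a general point of $D=\{s_1=0\}$. Writing $\omega=\sum ds_i\wedge\alpha_i$ defines holomorphic $1$-forms $\alpha_i$ on the fibres outside $D$. Let $h_{ij}$ be their Hodge inner products with respect to $\kappa$. Outside $D$, and up to positive constants,
\[ T'=\sqrt{-1}\sum h_{ij}\,ds_i\wedge d\overline s_j,\qquad f_*|\omega^n|^2=\det(h_{ij})\,|ds_1\wedge\dots\wedge ds_n|^2. \]

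After extracting a root of $s_1$, the family of abelian varieties has semiabelian reduction along $D$. In a frame of invariant differentials of the semiabelian model, the Hodge metric lies between a positive constant and a multiple of $|\log|s_1||$. This is the usual asymptotic behaviour of the period matrix; see \cite{FC}. The $\alpha_i$ are meromorphic in such a frame. Since our point of $D$ is general, there are rational numbers $a_i$ and a constant $C$ with
\[ C^{-1}|s_1|^{-2a_i}\le h_{ii}\le C\,|s_1|^{-2a_i}\,\big|\log|s_1|\big|. \]

The current $T'$ has locally finite mass, so $a_1<1$. For $\varepsilon>0$ the function $|s_1|^{2\varepsilon}$ is bounded and plurisubharmonic, so $T'\wedge dd^c|s_1|^{2\varepsilon}$ also has locally finite mass \cite[Ch.~III, \S3]{De}. Thus $|s_1|^{2\varepsilon-2}h_{ii}$ is integrable for $i\ge2$ and all $\varepsilon>0$, which gives $a_i\le0$ for $i\ge2$. By Hadamard's inequality,
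\[ \det(h_{ij})\le C^n\,|s_1|^{-2a_1}\,\big|\log|s_1|\big|^n, \]
and the right-hand side is integrable. So $|\omega^n|^2$ is integrable near a general point of $Q$. This is a contradiction.
\end{proof}

\begin{example}
Let $M$ be the smooth locus of the surface $y^2=x^3+b^k$, $k\ge1$, with $\omega=db\wedge dx/y$ and $f=b$. The periods are proportional to $b^{-k/6}$, so $v$ is proportional to $|b|^{-k/3}$. The system is tame exactly when $k\le5$. For $k=1,\dots,5$, the variety $\Mbar$ is a smooth elliptic surface whose central fibre has Kodaira type $II$, $IV$, $I_0^*$, $IV^*$, $II^*$ respectively.
\end{example}

\section{Quantization theorem and Duflo type theorem for integrable systems}\label{sec:main}

Let $f:\Mbar\to B$ be a projective morphism onto a smooth affine variety, with $f_*\cO_{\Mbar}=\cO_B$. Assume that $\Mbar$ has terminal singularities and trivial canonical sheaf. Let $N\subset\Mbar$ be an open subset whose complement has codimension at least four. Let $V\subset B$ be a nonempty affine open subset such that $A=f^{-1}(V)$ is contained in $N$ and smooth over $V$.

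\begin{lemma}\label{lem:kollar}
We have $\Gamma(N,\cO)=\cO(B)$. The restriction $H^q(N,\cO)\to H^q(A,\cO)$ is injective for $q\le2$, and for all $q$ if $N=\Mbar$. The same holds for the restriction to the complex manifold $A_\Delta$ lying over a ball $\Delta\subset V$.
\end{lemma}

\begin{proof}
Terminal singularities are rational, hence Cohen--Macaulay. The local cohomology of $\cO$ along $\Mbar\setminus N$ therefore vanishes in degrees at most three, and $H^q(N,\cO)=H^q(\Mbar,\cO)$ for $q\le2$.

For a resolution $\rho:\Mtil\to\Mbar$, we have $R\rho_*\cO(K_{\Mtil})=\cO(K_{\Mbar})\cong\cO_{\Mbar}$. By Koll\'ar's theorem \cite[Theorem~2.1]{Kol}, the higher direct images of the canonical sheaf of a smooth variety under a projective surjection are torsion free. So $R^qf_*\cO_{\Mbar}$ is torsion free. Since $B$ is affine, $H^q(\Mbar,\cO)$ is its module of sections, and a section which vanishes on $V$ or on $\Delta$ is zero.
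\end{proof}

\begin{proposition}\label{pro:core}
Assume moreover that $N$ is smooth and symplectic, and that the fibres of $A\to V$ are Lagrangian. Suppose that $[\Theta-\Theta_0]$ vanishes on one of these fibres.
\begin{enumerate}
\item On $N$, every solution of \eqref{eq:fedosov} modulo $\hbar^k$ extends to an exact solution.
\item For every solution $\gamma$, the map $f^*$ lifts to an isomorphism $\cO(B)[[\hbar]]\cong\Gamma(N,\cO_\gamma)$.
\item If $N=\Mbar$, then $H^\bullet(N,\cO_\gamma)$ is a flat, graded commutative deformation of $H^\bullet(N,\cO)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Y\to N$ be the Jouanolou torsor. Its part over $A$ is $Y\times_BV$, which is affine, so Proposition~\ref{pro:generic} applies to it.

(1) Let $\gamma$ be a solution modulo $\hbar^k$. By Proposition~\ref{pro:generic}(1), its restriction to $A$ is congruent modulo $\hbar^k$ to an exact solution. So its obstruction class in $H^2(N,\cO)$ vanishes on $A$. By Lemma~\ref{lem:kollar} this class is zero, and we continue by induction on $k$.

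(2) and (3). Let $q=0$, or let $q$ be arbitrary if $N=\Mbar$. Consider the connecting map
\[ H^q(N,\cO_\gamma/\hbar^k)\longrightarrow H^{q+1}(N,\cO) \]
of the reduction from $\hbar^{k+1}$ to $\hbar^k$. The corresponding map for $A$ is zero by Proposition~\ref{pro:generic}(2). By Lemma~\ref{lem:kollar}, it is zero for $N$ as well. Thus all reduction maps are onto, and $H^q(N,\cO_\gamma/\hbar^k)$ is a successive extension of $k$ copies of $H^q(N,\cO)$. The same is true for $A$, so the restriction to $H^q(A,\cO_\gamma/\hbar^k)$ is injective. Graded commutativity is therefore inherited from $A$.

Passing to the limit over $k$ gives (3), and shows that $\Gamma(N,\cO_\gamma)$ is a flat commutative deformation of $\cO(B)$. Such a deformation is trivial, because $B$ is smooth and affine.
\end{proof}

\begin{theorem}[Quantization theorem for integrable systems]\label{thm:main}
Let $f:M\to B$ be an algebraically completely integrable system which has finite volume, or which is symplectic and tame. Then there exist a quantization $\cO_\hbar$ of $M$ and a morphism of $\CC[[\hbar]]$-algebras $\cO(B)[[\hbar]]\to\Gamma(M,\cO_\hbar)$ lifting $f^*$. In the symplectic and tame case, one can take $c(\cO_\hbar)=0$.
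\end{theorem}

\begin{proof}
Suppose first that the system is symplectic and tame. By Propositions~\ref{pro:tame} and~\ref{pro:model}, it has a model $\Mbar$ whose smooth locus $N$ satisfies the hypotheses of Proposition~\ref{pro:core}. Take $\Theta=\Theta_0$, extend $\gamma_0$ to a solution $\gamma$ on $N$, and restrict $\cO_\gamma$ to $M$.

In the general case, let $N\supset M$ be the locus where the model $\Mbar$ of Proposition~\ref{pro:model} is a local complete intersection. Consider the algebroid $\cA(\hbar\pi)$ on $N$. After an \'etale base change, $A\to V$ has a section and is an abelian scheme. So Proposition~\ref{pro:poisson} applies on some $A_\Delta$. It shows that the obstruction to lifting any object modulo $\hbar^k$ vanishes on $A_\Delta$. By Lemma~\ref{lem:kollar}, the obstruction vanishes on $N$. Hence there is an object over $\CC[[\hbar]]$, whose endomorphisms form a quantization $\cO_\hbar$ of $N$.

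By Proposition~\ref{pro:poisson} again, $f^*$ lifts to an isomorphism $\cO(\Delta)[\hbar]/\hbar^k\cong\Gamma(A_\Delta,\cO_\hbar/\hbar^k)$ for every $k$. These algebras are thus commutative, and the reduction maps between them are onto. The proof of Proposition~\ref{pro:core}(2), with $A_\Delta$ in place of $A$, now gives $\Gamma(N,\cO_\hbar)\cong\cO(B)[[\hbar]]$. We conclude by restricting to $M$.
\end{proof}

\begin{theorem}[Duflo type theorem for Lagrangian fibrations]\label{thm:duflo}
Let $f:M\to B$ be a projective morphism with connected fibres from a smooth symplectic variety onto a smooth affine variety, whose general fibre $F$ is Lagrangian. For a quantization $\cO_\hbar$ of $M$, the following are equivalent:
\begin{enumerate}
\item $c(\cO_\hbar)$ restricts to zero on $F$;
\item $f^*$ lifts to an isomorphism of algebras $\cO(B)[[\hbar]]\cong\Gamma(M,\cO_\hbar)$;
\item $H^\bullet(M,\cO_\hbar)$ is a flat, graded commutative deformation of $H^\bullet(M,\cO_M)$.
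\end{enumerate}
Every class in $\hbar H^2(M,\CC)[[\hbar]]$ vanishing on $F$ is the class of a quantization.
\end{theorem}

\begin{proof}
Take $N=\Mbar=M$. Proposition~\ref{pro:core} gives the last assertion and shows that (1) implies (3). Condition (3) implies (2), since $B$ is smooth and affine. Finally, (2) implies (1) by Proposition~\ref{pro:generic}(3), applied over an open set $V$ which has \'etale coordinates.
\end{proof}

We next pass from formal series to differential operators.

\begin{corollary}\label{cor:operators}
Let $f:M\to B$ be a tame algebraically completely integrable system.
\begin{enumerate}
\item If $M=\CC^{2n}$ with its standard form and $f=(f_1,\dots,f_n)$, there are $F_i\equiv f_i\pmod\hbar$ in $\cO(\CC^{2n})[[\hbar]]$ which commute for the Moyal product. If $\omega$ and the $f_i$ are homogeneous for some positive weights of the Darboux coordinates, the $F_i$ can be chosen polynomial in $\hbar$.
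\item If $M=T^*X$ for a smooth variety $X$, and $f^*\cO(B)$ is a graded subalgebra of $\bigoplus_k\Gamma(X,S^kT_X)$, then $f^*\cO(B)$ is the algebra of symbols of a commutative algebra of global differential operators on half-densities of $X$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\gamma$ be the solution on $N$ with $\Theta=\Theta_0$ used in Theorem~\ref{thm:main}. In the homogeneous cases, $\CC^*$ acts on $N$, and by Remark~\ref{rem:weights} we can take $\gamma$ even and homogeneous. Then $D_\gamma$ commutes with the projections onto weight components. So every homogeneous element of $\cO(B)$ has a homogeneous lift in the commutative algebra $\Gamma(N,\cO_\gamma)$. It remains to identify the restriction of $\cO_\gamma$ to $M$.

(1) With the trivial connection and the linear charts of $\CC^{2n}$, the form $\gamma_0$ is fibrewise linear. It is an exact solution and gives the Moyal product. Since $H^1(M,\cO)=0$, Lemma~\ref{lem:obstruction}(2) shows that $\gamma|_M$ is gauge equivalent to $\gamma_0$, equivariantly in the homogeneous case. A homogeneous series in variables of positive weight is a polynomial.

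(2) Take the fibre product of $p^{-1}(M)$ with a Jouanolou torsor of $M$. This gives an affine torsor over $M$, to which we pull back $\gamma$. Apply Section~\ref{sec:adapted} to the projection $T^*X\to X$, with invariant choices. By \eqref{eq:linear}, $\gamma_0$ is then an exact solution.

Both $\gamma$ and $\gamma_0$ are even in $\hbar$. Their first difference therefore occurs at some order $l\ge2$, and its class in $H^1(T^*X,\cO)$ has weight $1-l<0$. But $H^1(T^*X,\cO)=\bigoplus_{k\ge0}H^1(X,S^kT_X)$ has no negative weights. By induction, $\gamma|_M$ is equivariantly gauge equivalent to $\gamma_0$.

Let $g,h$ be local functions and $\xi,\eta$ local vector fields on $X$, regarded as functions on $T^*X$. Their images under $\tau$ lie in $\cN$, so they are sections of $\cO_{\gamma_0}$. With the convention $\{\xi,h\}=\xi(h)$, and omitting $\tau$, they satisfy
\[ g\star h=gh,\qquad[\xi,h]=\xi(h),\qquad[\xi,\eta]=\{\xi,\eta\},\qquad h\star\xi=h\xi-\tfrac\hbar2\,\xi(h). \]
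These are the defining relations of the Rees algebra of differential operators on half-densities, with $\xi$ acting as $\hbar$ times the Lie derivative. So this Rees algebra maps to the direct sum of the homogeneous components of $\cO_{\gamma_0}$. The map is bijective modulo $\hbar$, hence bijective by induction on the weight. Setting $\hbar=1$ in the homogeneous elements of $\Gamma(N,\cO_\gamma)$ gives the required algebra.
\end{proof}

When $X$ is the moduli space of stable bundles of coprime rank and degree on a curve, part (2) produces commuting operators quantizing the Hitchin Hamiltonians, without representation theory. It does not give the identification of their spectrum with opers, which is also proved in \cite{BD}.

The method applies to compact phase spaces as well.

\begin{corollary}
Let $f:M\to\PP^n$ be a Lagrangian fibration of a projective irreducible symplectic manifold. Then $M$ has a quantization $\cO_\hbar$ with $f_*\cO_\hbar\cong\cO_{\PP^n}[[\hbar]]$ as sheaves of algebras.
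\end{corollary}

\begin{proof}
The space $H^2(M,\cO)$ is spanned by the image of $[\overline\omega]\in H^2(M,\CC)$. At each order, we can therefore cancel the obstruction of Lemma~\ref{lem:obstruction} by adding to $\Theta$ a multiple of a closed form on $Y$ representing $[\overline\omega]$. This gives a quantization whose class is a multiple of $[\overline\omega]$, and so vanishes on the fibres. By Theorem~\ref{thm:duflo}, applied over affine open subsets, $f_*\cO_\hbar$ is a flat commutative deformation of $\cO_{\PP^n}$. It is trivial because $H^1(\PP^n,T_{\PP^n})=0$.
\end{proof}

Several ideas used above come from earlier work. The strategy of testing an obstruction on the general fibre and concluding by torsion freeness is due to Garay and van Straten \cite{GvS}. They apply it to the Chevalley--Eilenberg cohomology of the open phase space, where torsion freeness has to be assumed. We apply it to the coherent cohomology of a minimal model, where it is a theorem. Restriction to the abelian fibres already appears in Hitchin's study of differential operators on moduli spaces \cite{Hi}. Quantizations adapted to a Lagrangian fibration without singular fibres were studied in \cite{RY,BrD}. Sacc\`a \cite{Sa} used the minimal model program to compactify Lagrangian fibrations, and the symplectic statements of Section~\ref{sec:mmp} should be regarded as variants of her results. The use of the isogeny $[2]$ is an adaptation of Lieberman's trick for the cohomology of abelian schemes.

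We have not determined whether the volume hypothesis can be dropped, whether the theorems extend to semiabelian level sets, or whether the series in $\hbar$ can be summed outside the homogeneous case.

\end{document}
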